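\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{thm:main}}
\newtheorem*{thmB}{Theorem \ref{thm:H2}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\bS}{\mathbb S}
\newcommand{\D}{\mathbb D}
\newcommand{\m}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\Cl}{\mathrm{Cl}}
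\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dlog}{dlog}

\title{The Brauer group of the $K(n)$-local category at odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Brauer group of the $K(n)$-local category is $\Z_p^2\times\Z/(2p^n-2)$ when $n\ge2$, $p\ge5$ and $2p>n^2$. For the other odd primes and heights $n\geq 2$, apart from $(n,p)=(2,3)$, the same answer holds up to a summand annihilated by a power of $p$. Earlier calculations were confined to height one.
\end{abstract}
\maketitle

\section{Introduction}

Fix an odd prime $p$, and write $E_n$ for Morava $E$-theory of height $n$ over $k=\overline\F_p$, so that
\[
\pi_*E_n\cong W(k)[\![u_1,\dots,u_{n-1}]\!][u^{\pm1}].
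\]
This is a Galois extension of the $K(n)$-local sphere, with group $\G_n=\bS_n\rtimes\widehat\Z$. The subject of this paper is the Brauer group $\Br_n$ of the $K(n)$-local category, whose elements are Morita classes of $K(n)$-local Azumaya algebras.

Baker, Richter and Szymik \cite{BRS} introduced $K(n)$-local Brauer groups, and Hopkins and Lurie \cite{HL} described the Brauer group of $E_n$. For the sphere, the closest earlier work is that of Mor \cite{Mor1,Mor2}. He constructed a descent spectral sequence at every height, and for $n=1$ he computed the group of classes split by $KU_p$. It is $\Z/(p-1)$ for odd $p$, and has order $32$ for $p=2$. We know of no calculation of $\Br_n$, even modulo torsion, at any height $n\ge2$.

We give one that is uniform in the height.

\begin{thmA}
Let $p$ be odd, $n\ge2$ and $(n,p)\ne(2,3)$. Then
\[
\Br_n\cong\Z_p^2\times\Z/(2p^n-2)\times\beta_n,
\]
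where $\beta_n$ is annihilated by a power of $p$, and $\beta_n=0$ if $2p>n^2$. At height one, $\Br_1\cong\Z/(2p-2)$ for all odd $p$.
\end{thmA}

In particular, Azumaya algebras of infinite order appear from height two onwards. They come from cup products of the invertible spectrum $S^1$ with two characters of $\G_n$: the unramified character $\nu$, and the character $\zeta$ given by the reduced norm. We do not determine $\beta_n$ when $2p\le n^2$, and we do not treat $p=2$ or $(n,p)=(2,3)$.

Most of the work goes into the following algebraic statement. Let $\m\subset\pi_0E_n$ be the maximal ideal, and let $c\in H^1(\G_n,1+\m)$ be the class determined by the invertible module $\pi_2E_n$.

\begin{thmB}
Let $p$ be odd, $n\ge2$ and $(n,p)\ne(2,3)$. Then $H^2(\G_n,1+\m)$ is a free $\Z_p$-module with basis $\nu c$, $\zeta c$.
\end{thmB}

The corresponding $H^1$ governs Hopkins' Picard group. It was computed by Barthel, Schlank, Stapleton and Weinstein \cite{BSSW2}.

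\subsection*{Outline of proof}
We follow the strategy by which Heard, Li and Shi \cite{HLS} computed $\mathrm{Pic}(E_n^{hC_2})$ at all heights, using the methods of Mathew and Stojanoska \cite{MS}. One bounds a stem of the Picard spectral sequence from above, importing differentials from the additive spectral sequence in high filtration and treating the low filtrations by hand. One then attains the bound with classes built from suspensions. We apply this to the whole group $\G_n$, and to the $(-1)$-stem in place of the $0$-stem.

In \cite{HLS} the entry involving the units of $\pi_0E_n$ is elementary. Here it is Theorem~\ref{thm:H2}. As in \cite{BSSW2}, we pass to Drinfeld's symmetric space, whose cohomology is known by work of Colmez, Dospinescu and Nizio\l. In degree two there is a new obstacle, namely the Brauer group of Lubin--Tate space itself. In Appendix~\ref{app} we identify its $p$-torsion with the differential forms on the special fibre. We then prove that no nonzero form is invariant. This fact is used twice: it shows that no class is lost in passing to Drinfeld space, and it removes one class that appears there.

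These steps compute the group of classes split by $E_n$. In Section~\ref{sec:full} we use the formal inverse, together with the theorem of Hopkins and Lurie, to show that every class is split by $E_n$.

\section{Background}

We fix notation and state the results on Brauer groups and $p$-adic geometry that we will use.

\subsection{Lubin--Tate spectra}\label{ss:LT}
We use the Honda formal group, and abbreviate
\[
E=E_n,\quad \G=\G_n,\quad A=\pi_0E,\quad R=A/p,\quad U=1+\m,\quad q=p^n .
\]
Put $W=W(k)$ and $K=W[1/p]$. We take $|u|=2$. The following facts are standard.
\begin{enumerate}
\item A central element $a\in\Z_p^\times\subset\bS_n$ acts on $\pi_{2j}E$ by $a^j$.
\item The subgroup $F=\F_q^\times\subset\bS_n$ is a complement to a normal pro-$p$ subgroup. It acts on $\pi_2E/\m$ by a faithful character.
\item The ideal $(u_1,\dots,u_{h-1})\subset R$ defines the locus of height at least $h$. For $n\geq2$, the element $u_1u^{p-1}$ is invariant modulo $p$.
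\end{enumerate}
Let $\nu\colon\G\to\widehat\Z$ be the projection, and let $\zeta\colon\G\to\Z_p^\times/\mu_{p-1}\cong\Z_p$ be induced by the reduced norm. We have $A^\times=k^\times\times U$, and $c$ denotes the $U$-component of the cocycle $g\mapsto g(u)/u$. We keep the same names for the reductions of these classes.

All group cohomology is continuous. For a tower $\{M_i\}$ of discrete modules over a profinite group $H$, we write $H^*(H,\{M_i\})$ for the cohomology of $R\lim R\Gamma(H,M_i)$. It depends only on the underlying pro-object. For a tower of surjections it is the continuous cohomology of $\lim M_i$ \cite[Thm.~2.2]{Jannsen}. We identify $U$, $U/p=U/U^p$ and $\Omega^1_R$ with the towers of their $\m$-adic quotients. Since $p$ is odd, the $\m$-adic order of $x^p-1$ exceeds that of $x-1$ by exactly one for $1\neq x\in U$. Hence
\begin{equation}\label{eq:Umodp}
0\to U\xrightarrow{p}U\to U/p\to0
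\end{equation}
is an exact sequence of pro-objects.

\subsection{Brauer groups}
Let $\cC$ be the category of $K(n)$-local spectra. For a commutative algebra $B$ in $\cC$, let $\Mod_B$ denote its modules in $\cC$. Following \cite{HL}, a $B$-algebra is \emph{Azumaya} if its tensor product with some other $B$-algebra is Morita equivalent to $B$. Thus $\Br(B)$ is the group of invertible presentable $\Mod_B$-linear categories $\cM$ such that $\cM$ and $\cM^{-1}$ are categories of modules over $B$-algebras. We put $\Br_n=\Br(L_{K(n)}S^0)$.

There is an Azumaya $E$-algebra $\Cl$ with
\[
\pi_*\Cl=(\pi_*E)[y]/(y^2-u),\qquad |y|=1,
\]
and it is determined up to equivalence by this $\pi_*E$-algebra \cite{BRS,GL}. It lifts the generator of the Brauer--Wall group $\mathrm{BW}(k)=\Z/2$.

\begin{thm}[Hopkins--Lurie]\label{thm:HL}
The group $\Br(E)/\langle\Cl\rangle$ has a separated decreasing filtration, natural for automorphisms of $E$, whose successive quotients are $\m^j\pi_{-2}E/\m^{j+1}\pi_{-2}E$ for $j\ge2$.
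\end{thm}

\begin{rem}
This is the main theorem of \cite{HL}, in the form its proof takes before a generator of $\pi_2E/\m$ is chosen. The filtration comes from the Postnikov tower of the unit in synthetic $E$-modules, which is functorial in $E$. The quotient for $j=2$ consists of quadratic forms on $(\m/\m^2)^\vee$ with values in $\pi_{-2}E/\m$. The later quotients are the Ext groups in the $(-2)$-stem of the $E/\m$-based Adams spectral sequence of $E$. We need the theorem only in Section~\ref{sec:full}.
\end{rem}

\subsection{The two towers}
Let $n\ge2$. Let $\D$ be the rigid generic fibre of $\operatorname{Spf}A$, an open polydisc over $K$. It is the union of the $\G$-stable affinoids
\[
\D_e=\{|u_i|^{(p-1)e}\le|p|\ \text{ for all } i\},\qquad e=1,2,4,8,\dots.
\]
Let $\cH\subset\mathbb P^{n-1}_{\Q_p}$ be the complement of the rational hyperplanes. Put $G=GL_n(\Z_p)$ and $\Pi=G\times\Gal(\overline\Q_p/\Q_p)$, and let $\cH_m$ be the standard exhaustion of $\cH$ by $G$-stable affinoids.

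\begin{thm}[Faltings, Scholze--Weinstein]
There is an isomorphism $[\D/\G]\cong[\cH/G]$ of v-stacks over $\operatorname{Spd}\Q_p$.
\end{thm}

See \cite[\S7]{SW}; this formulation is the one used in \cite{BSSW1,BSSW2}. Call the common stack $\cX$. Hochschild--Serre descent on the two exhaustions gives spectral sequences
\begin{align}
H^a(\G,\{H^b(\D_e,\mu_p)\}_e)&\Longrightarrow H^{a+b}(\cX,\mu_p),\label{eq:LT}\\
H^a(\Pi,\{H^b(\cH_{m,\mathbb C_p},\mu_p)\}_m)&\Longrightarrow H^{a+b}(\cX,\mu_p).\label{eq:Dr}
\end{align}
They are modules over $H^*(\G,\F_p)$ and $H^*(\Pi,\F_p)$ respectively.

Let $\St_b^*$ be the dual of the $b$-th generalized Steinberg representation over $\F_p$. We have $\St_0^*=\F_p$, and $\St_b^*=0$ for $b\ge n$. For $0<b<n$, it is a closed submodule of the $\F_p$-valued measures on the rational points of a partial flag variety of positive dimension. Let $\cD$ be the module of measures on the set $G/P$ of rational hyperplanes. Then there is an exact sequence
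\begin{equation}\label{eq:St}
0\to\St_1^*\to\cD\to\F_p\to0 .
\end{equation}

\begin{thm}[Colmez--Dospinescu--Nizio\l]\label{thm:CDN}
The tower $\{H^b(\cH_{m,\mathbb C_p},\F_p)\}_m$ is $\Pi$-equivariantly pro-isomorphic to the tower of finite quotients of $\St_b^*(-b)$.
\end{thm}

\begin{proof}
By \cite[Thm.~1.1]{CDN}, there is an equivariant topological isomorphism $H^b(\cH_{\mathbb C_p},\F_p)\cong\St_b^*(-b)$. These groups are Hausdorff, so the $\lim^1$ terms of the towers vanish. Each term of a tower is the \'etale cohomology of a countable ring \cite[Thm.~3.2.1]{Huber}, and so is countable. A tower of countable groups with $\lim^1=0$ is Mittag-Leffler, which gives the stated form.
\end{proof}

\section{The second cohomology of the units}

Throughout this section $n\ge2$ and $(n,p)\neq(2,3)$. We prove Theorem~\ref{thm:H2} by comparing \eqref{eq:LT} and \eqref{eq:Dr} in total degree at most three.

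\subsection{Invariant differential forms}
For $1\le h\le n-1$, let $R_h=R/(u_1,\dots,u_{h-1})$, with fraction field $Q_h$. The following lemma is not new; much more is now known about invariant subvarieties \cite{Ma}. We include a short proof by the method of Torii \cite{Torii}.

\begin{lem}\label{lem:functions}
We have $Q_h^{\bS_n}=k$.
\end{lem}

\begin{proof}
First let $h=n-1$. An element of $\bS_n$ acting trivially on $k[\![u_{n-1}]\!]$ lifts to an automorphism of the formal group over this ring. The two geometric fibres have heights $n$ and $n-1$. The field generated by the element therefore has degree over $\Q_p$ dividing both $n$ and $n-1$, so the element is central. Thus $\bS_n$ acts through an infinite group. A nonconstant invariant would generate a complete subfield of finite index in $k(\!(u_{n-1})\!)$ that is fixed by this infinite group, which is impossible.

Now let $h<n-1$, and assume the result for $h+1$. The formal group over $Q_{h+1}$ has height $h+1$. Its isomorphisms with the Honda group form an $\bS_{h+1}$-torsor $\operatorname{Spec}L$. We claim that $L$ is a field. Gross \cite[Thm.~3.5]{Gross} proved that the analogous torsor is connected for any formal group over $\kappa[\![s]\!]$, with $\kappa$ algebraically closed, whose $p$-series begins with $sx^{p^{h+1}}$ and whose special fibre has height $h+2$. The claim follows on embedding $R_{h+1}$ in such a ring, with $s=u_{h+1}$.

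Complete $R_h$ at the prime $(u_h)$, and let $\cO_L$ be the complete unramified extension with residue field $L$. It carries commuting actions of $\bS_n$ and $\bS_{h+1}$. Its formal group is a deformation of the Honda group of height $h+1$, of height at least $h$. It is therefore classified by a map $k[\![w]\!]\to\cO_L$, where $k[\![w]\!]$ is the height $\ge h$ locus in the deformation space of that group. This map is $\bS_{h+1}$-equivariant and $\bS_n$-invariant, and it sends $w$ to a uniformizer.

An $\bS_n$-invariant element of $L$ has an invariant minimal polynomial over $Q_{h+1}$, so $L^{\bS_n}=k$. Expanding in powers of $w$ shows that the $\bS_n$-invariants in the fraction field of $\cO_L$ are $k(\!(w)\!)$. Hence $Q_h^{\bS_n}\subset k(\!(w)\!)^{\bS_{h+1}}$. This is $k$, by the first paragraph applied at height $h+1$.
\end{proof}

\begin{prop}\label{prop:forms}
There is no nonzero $\bS_n$-invariant element of $\Omega^1_{Q_1}$.
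\end{prop}

\begin{proof}
Write $Q=Q_1$, and let $X$ be the universal $p$-divisible group over $R$. The Kodaira--Spencer map is an equivariant isomorphism $\omega_X\otimes\omega_{X^\vee}\cong\Omega^1_R$ \cite{Illusie}. Over $Q$, both $X$ and $X^\vee$ are ordinary. The inverses of their Verschiebungs give an injective, equivariant, $p$-linear operator $\varphi$ on $\Omega^1_Q$. Its fixed vectors are the Galois invariants in
\[
V=X^\vee[p](\overline Q)\otimes_{\F_p} X[p](\overline Q).
\]
By Lemma~\ref{lem:functions}, invariant forms that are independent over $k$ are independent over $Q$. So the invariant forms make up a finite-dimensional $k$-vector space. It is stable under $\varphi$, and is therefore spanned by $\varphi$-fixed vectors. It remains to show that $V$ has no Galois invariants.

Write $[p](x)=f(x^p)$. The series $f(y)/y$ has constant term $u_1$, so $R[\![y]\!]/(f(y)/y)$ is a regular local ring, and in particular a domain. Thus the Galois group of $Q$ is transitive on the nonzero elements of $X[p](\overline Q)\cong\F_p^{n-1}$. If $n\ge3$, it follows that $V$ is irreducible of dimension at least two.

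If $n=2$, then $X^\vee$ is also a universal deformation of a formal group of height two. Both Hasse invariants have a simple zero, so the two factors of $V$ are the same character of order $p-1$. Its square is nontrivial because $p\ge5$.
\end{proof}

\begin{cor}\label{cor:dlog}
The image of $c$ under $\dlog\colon H^1(\G,U/p)\to H^1(\bS_n,\Omega^1_R)$ is nonzero.
\end{cor}

\begin{proof}
Since $u_1u^{p-1}$ is invariant modulo $p$, we have $\dlog(g(u)/u)=(g-1)\dlog u_1$. If this were $(g-1)\eta$ for some $\eta\in\Omega^1_R$, then $\dlog u_1-\eta$ would be an invariant form with a pole. This contradicts Proposition~\ref{prop:forms}.
\end{proof}

\subsection{The spectral sequence for Lubin--Tate space}
Write $(x)$ for the Kummer class of a unit $x$. Let $\lambda\colon\Z_p^\times\to\F_p$ be the homomorphism with $\lambda(1+p)=1$, and let $\xi\in H^1(\Q_p,\F_p)$ be its composite with the cyclotomic character.

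\begin{prop}\label{prop:LTside}
The Kummer map
\[
H^a(\G,\F_p)\cdot(p)\ \oplus\ H^a(\G,U/p)\longrightarrow H^{a+1}(\cX,\mu_p)
\]
is bijective for $a=1$ and injective for $a=2$. For $a=2$, its image does not contain $\xi c$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:disc}, the coefficients in rows $b=0,1,2$ of \eqref{eq:LT} are $0$, $\F_p\cdot(p)\oplus U/p$ and $\Omega^1_R$. The entry in position $(0,2)$ vanishes by Proposition~\ref{prop:forms}. This proves the first statement, and shows that the image for $a=2$ consists of the classes of filtration at least two.

Now restrict to $[\D/\bS_n]$. By Theorem~\ref{thm:disc}(3), the class $\xi c$ is represented in position $(1,2)$ by a nonzero multiple of $\dlog c$. This is nonzero by Corollary~\ref{cor:dlog}, and no differential ends in column one. So $\xi c$ does not have filtration two.
\end{proof}

\subsection{The spectral sequence for Drinfeld space}

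\begin{lem}\label{lem:GLn}
\begin{enumerate}
\item The group $H^1(G,\F_p)$ is spanned by $\lambda\circ\det$, and $H^2(G,\F_p)=0$.
\item We have $H^0(G,\St_b^*)=0$ for $b\ge1$.
\item We have $H^a(G,\cD)=0$ for $a\le n-1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) It suffices to show that $H^1$ and $H^2$ of $SL_n(\Z_p)$ with coefficients in $\F_p$ vanish. This group is perfect under our hypotheses. For $n=2$ it is an orientable Poincar\'e duality group of dimension three, so $H^2$ is dual to $H^1$. For $n\ge3$, the congruence subgroup property makes it a direct factor of the profinite completion of $SL_n(\Z)$. Its $H^2$ therefore embeds in $H^2(SL_n(\Z),\F_p)$. This vanishes, because $SL_n(\Z)$ is perfect and its Schur multiplier is a finite $2$-group \cite{Milnor,vdK}.

(2) An invariant measure on a flag variety gives the same mass to all residue classes modulo $p^r$. The number of classes modulo $p^{r+1}$ in one class modulo $p^r$ is divisible by $p$. So the measure is zero.

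(3) Let $G_1$ be the kernel of reduction modulo $p$. The groups $G_1$ and $P_1=P\cap G_1$ are uniform, of dimensions $n^2$ and $n^2-n+1$. By Poincar\'e duality \cite{Lazard} and Shapiro's lemma, $H^a(G_1,\cD)$ is dual to the representation of $GL_n(\F_p)$ induced from $H^{n^2-a}(P_1,\F_p)$. This is zero for $a<n-1$. For $a=n-1$, the group $P(\F_p)$ acts on $H^{n^2-a}(P_1,\F_p)$ through the inverse of the determinant of its adjoint representation. That character is nontrivial, so there are no $G$-invariants. The Hochschild--Serre spectral sequence finishes the proof.
\end{proof}

\begin{prop}\label{prop:Drside}
The spectral sequence $\cE_r^{a,b}$ of \eqref{eq:Dr} has the following properties.
\begin{enumerate}
\item We have $\cE_2^{0,b}=0$ for $b\ge1$, and $\cE_2^{1,2}=0$.
\item The group $\cE_2^{1,1}$ has dimension one, and $H^1(\Pi,\F_p)\otimes\cE_2^{1,1}\to\cE_2^{2,1}$ is injective.
\item The group $\cE_\infty^{2,1}$ has dimension at most three.
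\end{enumerate}
\end{prop}

\begin{proof}
By Theorem~\ref{thm:CDN}, $\cE_2^{a,b}=H^a(\Pi,\St_b^*(1-b))$. Part (1) follows from Lemma~\ref{lem:GLn}(2) and the vanishing of $H^0(\Q_p,\F_p(-1))$. By Lemma~\ref{lem:GLn}(3), $H^a(\Pi,\cD)=0$ for $a\le n-1$. So \eqref{eq:St} gives an isomorphism $H^0(\Pi,\F_p)\cong\cE_2^{1,1}$ and an exact sequence
\[
0\to H^1(\Pi,\F_p)\to\cE_2^{2,1}\to H^2(\Pi,\cD).
\]
This proves (2). Since $H^1(\Pi,\F_p)$ has dimension three, it also proves (3) for $n\ge3$.

Let $n=2$. Then $G$ is an orientable Poincar\'e duality group of dimension four. The algebra $H^*(P,\F_p)$ is exterior on $\lambda t_1$ and $\lambda t_2$, where $t_1,t_2$ are the diagonal entries, because the diagonal torus has no cohomology with coefficients in $H^1$ of the unipotent radical. Hence $H^2(\Pi,\cD)=H^2(G,\cD)=H^2(P,\F_p)^*$ has dimension one, and $\dim\cE_2^{2,1}\le4$. The spectral sequence has only two rows. It is therefore enough to find a nonzero class of $\cE_2^{4,0}$ that vanishes on $\cX$. We show that $x\cdot(1+p)$ is one, where $0\ne x\in H^3(G,\F_p)$.

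Let $Y$ be the set of linear forms on $\Z_p^2$ that are nonzero modulo $p$. Let $N$ be the profinite $\F_p$-vector space with generators $[\ell]$, for $\ell\in Y$, and $z$, subject to $[a\ell]=[\ell]+\lambda(a)z$ for $a\in\Z_p^\times$. It is an extension
\[
0\to\F_pz\to N\to\cD\to0 .
\]
The dual extension has class $\pm\lambda t_i\in H^1(P,\F_p)=H^1(G,\cD^*)$, where $t_i$ is the character by which $P$ scales the equation of its hyperplane. Its connecting map $H^1(G,\F_p)\to H^2(P,\F_p)$ is injective, since $(\lambda t_1+\lambda t_2)\cdot\lambda t_i\ne0$. By Poincar\'e duality, $H^3(G,\F_pz)\to H^3(G,N)$ is zero.

Let $N^0\subset N$ be the preimage of $\St_1^*$. Since $N/N^0=\F_p$ and $H^2(G,\F_p)=0$, the class $xz$ already vanishes in $H^3(G,N^0)$. The rule $[\ell]-[\ell']\mapsto(\ell/\ell')$ defines compatible equivariant maps $N^0\to H^1(\cH_m,\mu_p)$ that send $z$ to $(1+p)$. They are continuous, because $\ell/\ell'$ is a $p$-th power on $\cH_m$ when $\ell'$ is close to $\ell$. So $x\cdot(1+p)$ vanishes in $H^3(G,\{H^1(\cH_m,\mu_p)\})$. As $H^0(\cH_m,\mu_p)=0$, this group maps to $H^4(\cX,\mu_p)$ by an edge homomorphism, and the class vanishes there too.
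\end{proof}

\subsection{The calculation of the cohomology group}

\begin{thm}\label{thm:H2}
Let $p$ be odd, $n\ge2$ and $(n,p)\ne(2,3)$. Then $H^2(\G,U)$ is a free $\Z_p$-module with basis $\nu c$, $\zeta c$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:CDN} and Lemma~\ref{lem:GLn}(2), we have $H^1(\cX,\F_p)=H^1(\Pi,\F_p)$. The classes $\nu$ and $\xi$ form a basis of $H^1(\Q_p,\F_p)$. The class $\zeta$ remains nonzero on $\cX_{\mathbb C_p}=[\D_{\mathbb C_p}/\bS_n]$. So $\nu,\xi,\zeta$ form a basis of $H^1(\Pi,\F_p)$. Local class field theory, the K\"unneth formula and Lemma~\ref{lem:GLn}(1) now give bases
\[
H^2(\Pi,\mu_p)=\langle\,\nu\cdot(p),\ \zeta\cdot(p),\ \zeta\cdot(1+p)\,\rangle,\qquad
H^3(\Pi,\mu_p)=\langle\,\zeta\nu\cdot(p)\,\rangle .
\]

Consider total degree two. By Proposition~\ref{prop:Drside}, $H^2(\Pi,\mu_p)$ embeds in $H^2(\cX,\mu_p)$ with codimension at most one. Under the isomorphism of Proposition~\ref{prop:LTside}, its three basis elements are killed by $\dlog$. The class $c$ is not, by Corollary~\ref{cor:dlog}. Hence $c$ projects to a generator of $\cE_2^{1,1}$, and
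\begin{equation}\label{eq:H1}
H^1(\G,U/p)=\langle\,\zeta\cdot(1+p),\ c\,\rangle .
\end{equation}

Consider total degree three. The generator of $\cE_2^{1,1}$ survives and $\cE_2^{0,2}=0$, so no differential ends in $\cE^{3,0}$ or $\cE^{2,1}$. Proposition~\ref{prop:Drside} then shows that $H^3(\cX,\mu_p)$ has basis
\[
\zeta\nu\cdot(p),\qquad \nu c,\qquad \zeta c,\qquad \xi c .
\]
The image of the injection in Proposition~\ref{prop:LTside} contains the first three classes and not the fourth. So it is the span of the first three. The first lies in the summand $H^2(\G,\F_p)\cdot(p)$. Therefore $\nu c$ and $\zeta c$ form a basis of $H^2(\G,U/p)$.

Finally, use the long exact sequence of \eqref{eq:Umodp}. Both classes in \eqref{eq:H1} lift to $H^1(\G,U)$, so $H^2(\G,U)$ has no $p$-torsion. The classes $\nu c$ and $\zeta c$ also lift, so they form a basis of $H^2(\G,U)/p$. Since $H^2(\G,U)$ is derived $p$-complete, the theorem follows.
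\end{proof}

\section{The relative Brauer group}

In this section $n\ge1$. We compute the kernel $\Br_n^0$ of $\Br_n\to\Br(E)$.

\subsection{The Picard spectral sequence}
The spectral sequence below is that of \cite{MS,GL} for finite groups, and that of Mor \cite{Mor1,Mor2} for the stabilizer group. We give the details that we need for the residue field $k$.

Galois theory \cite{DH,Rognes,Mathew} attaches to each finite $\G$-set $T$ a dualizable commutative algebra $\cO(T)$ in $\cC$, with $\cO(\G/V)=E^{hV}$. Extend this to profinite $\G$-sets by taking colimits. Products of $\G$-sets go to tensor products, $\cO(\G)=E$, and $\pi_*\cO(\G\times Y)$ is the ring $C(Y,\pi_*E)$ of continuous functions. Let $\fp(T)$ be the Picard spectrum of $\Mod_{\cO(T)}$.

\begin{lem}\label{lem:pic}
We have $\pi_t\fp(\G\times Y)=C(Y,M_t)$, where $M_0=\Z/2$, $M_1=A^\times$, and $M_t=\pi_{t-1}E$ for $t\ge2$.
\end{lem}

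\begin{proof}
Only $t=0$ needs an argument. Choose an associative $E$-algebra structure on $E/\m$. If $M$ is invertible, then $M/\m$ is a compact module over $\cO(\G\times Y)/\m$, which is a filtered colimit of finite products of copies of $E/\m$.So $M/\m$ is locally free on $Y$, and it has rank one by the K\"unneth formula. After partitioning $Y$ and suspending, it is free on a class of degree zero. The Bockstein spectral sequences then collapse by evenness, so this class lifts to $M$. The resulting map $\cO(\G\times Y)\to M$ is an equivalence modulo $\m$, hence an equivalence.
\end{proof}

For a closed subgroup $H\subset\G$, put $\fp^{hH}=\operatorname{Tot}\fp(\G/H\times\G^{\bullet+1})$. The Picard spectral sequence is
\begin{equation}\label{eq:picss}
H^s(H,M_t)\Longrightarrow\pi_{t-s}\fp^{hH}.
\end{equation}

\begin{prop}\label{prop:descent}
There is an isomorphism $\Br_n^0\cong\pi_{-1}\fp^{h\G}$.
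\end{prop}

\begin{proof}
The map $L_nS^0\to E$ is descendable, by the theorem of Hopkins and Ravenel. Linear presentable categories satisfy descent along descendable maps \cite[Prop.~3.45]{Mathew}. Among the $L_nS^0$-linear categories, the $\cC$-linear ones are those for which $\cM\to\cM\otimes\cC$ is an equivalence, and this can be checked after base change. So they satisfy descent too. Taking invertible objects identifies $\pi_{-1}\fp^{h\G}$ with the group of invertible $\cC$-linear categories $\cM$ such that $\Mod_E(\cM)\simeq\Mod_E$. We must show that every such $\cM$ is a category of modules.

The category $\cM$ is dualizable over $\cC$, and $\cC$ is compactly generated, so $\cM$ is a dualizable stable category. We have
\[
\Mod_E(\cM)=\operatorname{colim}_V\Mod_{E^{hV}}(\cM),
\]
where $V$ runs over the open normal subgroups of $\G$. Passage to compact objects commutes with filtered colimits of dualizable categories, along functors whose right adjoints preserve colimits \cite[\S1]{Efimov}. Hence a compact generator $X$ of $\Mod_E(\cM)$ is extended from a compact object of some $\Mod_{E^{hV}}(\cM)$.

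Let $X_0\in\cM$ be the underlying object. It is compact because $E^{hV}$ is dualizable. Also $X$ is a retract of $E\otimes X_0$, because $E\otimes E^{hV}$ is a finite product of copies of $E$.

Since $\cC$ is generated by objects that are both compact and dualizable, the enriched functor $\operatorname{Hom}(X_0,-)\colon\cM\to\cC$ preserves colimits and is $\cC$-linear. If it kills an object $N$, it also kills $E\otimes N$. Then $E\otimes N=0$ because $X$ is a generator, and $N=0$ by descendability. Morita theory \cite[Prop.~4.8.5.8]{HA} now identifies $\cM$ with the modules over $\operatorname{Hom}(X_0,X_0)$.
\end{proof}

Let $\fu\to\fp$ be the cover with $\pi_0=0$, with $\pi_1$ given by $U$, and with the same higher homotopy groups as $\fp$. Its values are $p$-complete. Its cofibre $\ft$ has homotopy given by $\Z/2$ and $k^\times$, on which $p$ is invertible. So $\fu$ maps by an equivalence to the $p$-completion of $\fp$, and
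\begin{equation}\label{eq:split}
\fp\simeq\ft\times\fu .
\end{equation}

Our classes will be cup products, defined as follows. Let $\psi\colon\G\to\Lambda$ be a surjection with kernel $H$, where $\Lambda$ is $\widehat\Z$ or $\Z_p$, and let $\gamma$ be translation by $1\in\Lambda$. Let $\mathfrak a=\ft$ in the first case and $\mathfrak a=\fu$ in the second. Then
\begin{equation}\label{eq:fibre}
\mathfrak a^{h\G}\to\mathfrak a^{hH}\xrightarrow{\gamma-1}\mathfrak a^{hH}
\end{equation}
is a fibre sequence. Indeed, Postnikov towers and limits reduce this to the exactness of $0\to M\to C(\Lambda,M)\xrightarrow{\gamma-1}C(\Lambda,M)\to0$ for discrete torsion $M$, assumed $p$-primary when $\Lambda=\Z_p$. Restriction followed by the boundary map gives a homomorphism
\[
\psi\cup-\colon\pi_0\mathfrak a^{h\G}\to\pi_{-1}\mathfrak a^{h\G}.
\]
It is natural for Postnikov truncations, and on a single layer it is the cup product with $\psi$, up to sign.

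\subsection{The part prime to $p$}
One class in filtration one has to be ruled out by hand.

\begin{lem}\label{lem:odd}
We have $\pi_{-1}\ft^{hF}=0$.
\end{lem}

\begin{proof}
Since $H^2(F,k^\times)=0$, this group embeds in $H^1(F,\Z/2)$. By \eqref{eq:split}, a nonzero element gives an action of $F$ on $\Mod_E$, semilinear over its action on $E$, in which a generator $g$ takes the object $X=E$ to $\Sigma E$. Pass to the graded homotopy category, and replace it by an equivalent one on which the action is strict. Choose an isomorphism $\phi\colon X\to gX$ of degree one. The composite
\[
g^{q-2}\phi\circ\dots\circ g\phi\circ\phi\colon X\to X
\]
is multiplication by a unit $x\in\pi_{q-1}E$. By construction $g(x)\circ\phi=\phi\circ x$. As $x$ has even degree, this gives $g(x)=x$. But $g$ acts on $\pi_{q-1}E/\m$ by $-1$, which is a contradiction.
\end{proof}

\begin{prop}\label{prop:tame}
The group $\pi_{-1}\ft^{h\G}$ is cyclic of order $2(q-1)$, generated by $\nu\cup S^1$.
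\end{prop}

\begin{proof}
Restriction $\ft^{h\bS_n}\to\ft^{hF}$ is an equivalence, by \S\ref{ss:LT}(2). The $0$-stem of the spectral sequence for $F$ consists of $H^0(F,\Z/2)$, generated by $S^1$, and $H^1(F,k^\times)\cong\Z/(q-1)$, generated by $S^2$. No differential can end in either group. So $\pi_0\ft^{h\bS_n}$ is cyclic of order $2(q-1)$, generated by $S^1$, and $\gamma$ acts trivially on it. Now apply \eqref{eq:fibre} with $\psi=\nu$, together with Lemma~\ref{lem:odd}.
\end{proof}

\subsection{The $p$-primary part}
Let $\beta_n$ be the kernel of the edge map $\pi_{-1}\fu^{h\G}\to H^2(\G,U)$.

\begin{prop}\label{prop:exotic}
The group $\beta_n$ is annihilated by a power of $p$. It vanishes if $2p>n^2$ and $(n,p)\ne(2,3)$.
\end{prop}

\begin{proof}
By descendability, the additive spectral sequence $H^s(\G,\pi_tE)\Rightarrow\pi_{t-s}L_{K(n)}S^0$ has a horizontal vanishing line on some page $r$. Mathew and Stojanoska \cite[Cor.~5.2.3]{MS} give natural equivalences $\tau_{[t+1,2t]}\fp\simeq\Sigma\tau_{[t,2t-1]}\cO$ for $t\ge2$. So for $t$ large compared with $r$, the $r$-th page of \eqref{eq:picss} is a shift of the additive one. In each stem it therefore has only finitely many nonzero entries, and the spectral sequence converges strongly. It follows that $\beta_n$ has a finite filtration by subquotients of the groups
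\[
H^{2j+2}(\G,\pi_{2j}E),\qquad j\ge1 .
\]
Central elements act trivially on cohomology. So the $j$-th group is killed by $a^j-1$ for every $a\in\Z_p^\times$. This proves the first statement. It also shows that the $j$-th group vanishes unless $p-1$ divides $j$, in which case $2j+2\ge2p$.

The hypotheses of the second statement imply $n<p-1$. Then $\G/n\widehat\Z$ has $p$-cohomological dimension $n^2$ \cite{Lazard}, and $n\widehat\Z$ has no higher cohomology on $\pi_*E$ by the additive form of Hilbert's Theorem~90. Hence $H^s(\G,\pi_*E)=0$ for $s>n^2$, and all the groups above vanish.
\end{proof}

\begin{prop}\label{prop:wild}
If $n\ge2$ and $(n,p)\ne(2,3)$, then $\pi_{-1}\fu^{h\G}\cong\Z_p^2\times\beta_n$. If $n=1$, then $\pi_{-1}\fu^{h\G}=0$.
\end{prop}

\begin{proof}
The image of $S^2$ in $H^1(\G,U)$ is $\pm c$. Regarding $\nu$ as a map to $\Z_p$, we get classes $\nu\cup S^2$ and $\zeta\cup S^2$ whose images under the edge map are $\pm\nu c$ and $\pm\zeta c$. The edge map is $\Z_p$-linear, since it is induced by a map of $p$-complete spectra. By Theorem~\ref{thm:H2}, it is a surjection onto a free module of rank two, and so it splits.

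If $n=1$, then $U\cong W$, and $H^2(\G,U)\cong H^2(\Z_p^\times,\Z_p)=0$. Also $\beta_1=0$ by Proposition~\ref{prop:exotic}.
\end{proof}

\section{The Brauer group of the $K(n)$-local category}\label{sec:full}

It remains to show that no nontrivial class of $\Br(E)$ comes from the sphere.

\begin{prop}\label{prop:split}
We have $\Br_n=\Br_n^0$.
\end{prop}

\begin{proof}
The image in $\Br(E)$ of a class of $\Br_n$ is fixed by the formal inverse $-1\in\bS_n$. This element acts by $-1$ on each quotient in Theorem~\ref{thm:HL}. Since $p$ is odd, the image is either trivial or the class of $\Cl$.

Suppose it is the class of $\Cl$. Then $F$ acts semilinearly on the category of $\Cl$-modules. Let $g$ generate $F$, and let $X$ be the free module of rank one.

We claim that $gX\simeq X$. The unit $g(u)/u$ is a square in $A$, so $\Cl$ is equivalent to its twist by $g$. Hence some $g$-semilinear self-equivalence of the category fixes $X$. Any other differs from it by an $E$-linear self-equivalence. Since the category is invertible, the latter is given by an invertible $E$-module, so it is the identity or $\Sigma$ by Lemma~\ref{lem:pic}. As $y$ gives an equivalence $\Sigma X\simeq X$, the claim follows.

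An equivalence $gX\simeq X$ determines an automorphism $\sigma$ of the graded ring $\pi_*\Cl=A[y^{\pm1}]$ that extends $g$. The power $\sigma^{q-1}$ is conjugation by a unit of degree zero, so it is the identity. Write $\sigma(y)\equiv ay$ modulo $\m$, with $a\in k^\times$. Then $a^{q-1}=1$, so the order of $a^2$ divides $(q-1)/2$. On the other hand $y^2=u$, so $a^2$ has order $q-1$ by \S\ref{ss:LT}(2). This is a contradiction.
\end{proof}

\begin{thm}\label{thm:main}
Let $p$ be odd, $n\ge2$ and $(n,p)\ne(2,3)$. Then
\[
\Br_n\cong\Z_p^2\times\Z/(2p^n-2)\times\beta_n,
\]
where $\beta_n$ is annihilated by a power of $p$, and $\beta_n=0$ if $2p>n^2$. At height one, $\Br_1\cong\Z/(2p-2)$ for all odd $p$.
\end{thm}

\begin{proof}
By Propositions~\ref{prop:split} and~\ref{prop:descent} and the splitting \eqref{eq:split}, we have $\Br_n\cong\pi_{-1}\ft^{h\G}\times\pi_{-1}\fu^{h\G}$. The factors are given by Propositions~\ref{prop:tame}, \ref{prop:exotic} and~\ref{prop:wild}.
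\end{proof}

\begin{rem}
The group $\Z/(p-1)$ computed in \cite{Mor2} has index two in $\Br_1$. The remaining classes are not split by $KU_p$ until its residue field is enlarged.
\end{rem}

\appendix
\section{The cohomology of an open polydisc}\label{app}

Here we prove the statement used in Proposition~\ref{prop:LTside}. For the scheme $\operatorname{Spec}A[1/p]$ it follows directly from the work of Bloch and Kato. The point is to show that the analytic polydisc has no further classes.

\begin{thm}\label{thm:disc}
We have $H^0(\D_e,\mu_p)=0$, and the following hold.
\begin{enumerate}
\item The Kummer map is a pro-isomorphism $\F_p\cdot(p)\oplus U/p\cong\{H^1(\D_e,\mu_p)\}_e$.
\item There is an $\bS_n$-equivariant pro-isomorphism $\rho\colon\Omega^1_R\cong\{H^2(\D_e,\mu_p)\}_e$.
\item There is an $\alpha\in\F_p^\times$ such that $\xi\cdot(b)=\alpha\rho(\dlog b)$ for all $b\in U$.
\end{enumerate}
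\end{thm}

Let $L/K$ be a finite extension containing $\mu_p$, with uniformizer $\varpi$ and ramification index $(p-1)e$. Let $B$ be a strictly henselian local ring of residue characteristic $p$ that is a filtered colimit of smooth $\cO_L$-algebras. By Popescu's theorem, this includes power series rings over $\cO_L$. Put $\overline B=B/\varpi$ and $M(B)=H^2(B[1/p],\mu_p^{\otimes2})$. Let $\Fil^0=M(B)$, and for $m\ge1$ let $\Fil^m$ be generated by the symbols $\{x,y\}$ with $x\in1+\varpi^mB$.

\begin{thm}[Bloch--Kato]\label{thm:BK}
The group $M(B)$ is generated by symbols, and $\Fil^{pe}=0$. The map $\dlog$ on symbols of units and on symbols $\{x,\varpi\}$ embeds $\gr^0$ in $\Omega^2_{\overline B}\oplus\Omega^1_{\overline B}$. For $0<m<pe$, the formula
\[
\rho_m(\bar a\dlog\bar b,\ \bar f)=\{1+\varpi^ma,b\}+\{1+\varpi^mf,\varpi\}
\]
defines a surjection $\rho_m\colon\Omega^1_{\overline B}\oplus\overline B\to\gr^m$ with kernel $\{(\eta,f):d\eta=0,\ df=m\eta\}$.
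\end{thm}

This is \cite[Thm.~1.4 and Cor.~1.4.1]{BK}. There the cases $p\mid m$ and $p\nmid m$ are stated separately. We have merged them using the relation $\{1+\varpi^mf,-\varpi^mf\}=0$ for units $f$.

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
The group $H^0$ vanishes because $\D_e$ is connected, has a $K$-point, and $\mu_p(K)$ is trivial.

After an extension of degree prime to $p$, the affinoid $\D_e$ becomes a closed unit polydisc. So its Picard group has no $p$-torsion, and $H^1(\D_e,\mu_p)=\cO(\D_e)^\times/p$. Let $A_e$ be the ring of power-bounded functions on $\D_e$. Then $\cO(\D_e)^\times=p^\Z\times A_e^\times$, and $1+p^2A_e$ consists of $p$-th powers. The monomials $p^{-\lfloor|I|/((p-1)e)\rfloor}u^I$ form a topological $W$-basis of $A_e$. It follows that $\{A_e/p^2\}_e$ is pro-isomorphic to $\{A/(p^2,\m^r)\}_r$. This proves (1). We prove the rest in four steps.

\medskip\noindent
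\emph{Step 1: the map $\rho$.} Choose $\varpi_e$ with $\varpi_1^{p-1}=-p$ and $\varpi_{2e}^2=\varpi_e$. Put $L_e=K(\varpi_e)$ and $\Delta_e=\Gal(L_e/K)$. The field $L_1$ is $K(\mu_p)$, and contains a $p$-th root of unity $\epsilon\equiv1+\varpi_1$ modulo $\varpi_1^2$. If $\Delta_e$ acts on $\varpi_e$ by the character $\theta$, then the mod $p$ cyclotomic character is $\chi=\theta^e$.

Multiplication by $\epsilon$ identifies $H^2(A[1/p],\mu_p)$ with the $\chi$-eigenspace of $\Delta_1$ on $M(A\otimes\cO_{L_1})$. For $0\le m<p$, the group $\Delta_1$ acts on $\gr^m$ by $\chi^m$. So the eigenspace maps isomorphically to $\gr^1\cong\Omega^1_R$. This defines an $\bS_n$-equivariant isomorphism $\rho\colon\Omega^1_R\to H^2(A[1/p],\mu_p)$, which we then restrict to the $\D_e$. Explicitly,
\begin{equation}\label{eq:rho}
\rho\Bigl(\sum_i\bar a_i\dlog(1+u_i)\Bigr)\ \text{ is the $\chi$-component of }\ \sum_i\{1+\varpi_1a_i,\,1+u_i\}.
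\end{equation}
Over $L_1$, the class $\xi$ corresponds to a nonzero multiple of $(\epsilon)$. This proves (3).

\medskip\noindent
\emph{Step 2: reduction to local rings.} Let $B_e=\cO_{L_e}[\![t_1,\dots,t_{n-1}]\!]$, where $u_i=\varpi_et_i$, and let $\Delta_e$ act on it fixing the $u_i$. Let $\Theta_e\subset M(B_e)$ be the $\chi$-eigenspace. It equals $H^2(B_e[1/p]^{\Delta_e},\mu_p)$. There are restriction maps
\[
\cO(\D_{2e})\to B_{2e}[1/p]^{\Delta_{2e}}\to\cO(\D_e),
\]
and an affinoid has the same cohomology as its ring of functions \cite[Cor.~3.2.2]{Huber}. So the towers $\{H^2(\D_e,\mu_p)\}$ and $\{\Theta_e\}$ are pro-isomorphic. We must show that the kernels of $\rho\colon\Omega^1_R\to\Theta_e$ define the $\m$-adic topology, and that the cokernels are pro-zero.

\medskip\noindent
\emph{Step 3: the kernels.} Give the variables and their differentials degree one, and let $\iota$ be contraction with the Euler vector field. Thus $d\iota+\iota d=j$ in degree $j$. Let $\eta\in\Omega^1_R$ have lowest term $\eta_j\neq0$, of degree $j$. In \eqref{eq:rho}, choose the $a_i$ of order at least $j-1$ in the variables.

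If $j>(p-1)e$, then $\varpi_1a_i\in\varpi_e^{pe}B_e$, and so $\rho(\eta)=0$ in $\Theta_e$.

Suppose that $j<(p-1)e$, and put $m=e+j$. We claim that $\rho(\eta)$ lies in $\Fil^mM(B_e)$, with leading term
\begin{equation}\label{eq:lead}
\rho_m\bigl(\eta_j(t),\ \iota\eta_j(t)\bigr).
\end{equation}
This may be checked in the strict henselization of $B_e$ at the prime $(\varpi_e)$, since passing to that ring is injective on graded pieces by Theorem~\ref{thm:BK}. There the $t_i$ are units. The Steinberg relations $\{1+y+xy,-y(1+x)\}=0=\{1+y,-y\}$ give
\[
\{1+x,1+y\}=\Bigl\{1+\frac{xy}{1+y},\ -y(1+x)\Bigr\}.
\]
Take $x=\varpi_1a_i$ and $y=\varpi_et_i$, and sum over $i$. The result lies in $\Fil^m$ and has leading term \eqref{eq:lead}. That term is already in the $\chi$-eigenspace, which proves the claim.

If \eqref{eq:lead} were zero, then $d\eta_j=0$ and $d\iota\eta_j=m\eta_j$. This would give $j\eta_j=m\eta_j$, which is impossible because $m-j=e$ is prime to $p$. So $\rho(\eta)\ne0$ in $\Theta_e$. This proves the statement about kernels.

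\medskip\noindent
\emph{Step 4: the cokernels.} We show that the image of $\Theta_{8e}\to\Theta_e$ lies in the image of $\rho$.

In $B_{4e}\otimes\cO_{L_{8e}}$, every unit of $B_{8e}$ is constant modulo $\varpi_{8e}$. So every symbol of $M(B_{8e})$ has zero image in $\gr^0$ there. The quadratic base change is injective on $\gr^0$. Hence the image of $\Theta_{8e}\to\Theta_{4e}$ lies in $\Fil^1$.

Put $e'=4e$ and $\varpi=\varpi_{e'}$. Let $N\subset\Theta_{e'}$ be the sum of the image of $\rho$ and the kernel of $\Theta_{e'}\to\Theta_e$. The filtration is finite, so it suffices to show that every element of $\gr^m\Theta_{e'}$, for $0<m<pe'$, is represented by an element of $N\cap\Fil^m$.

On the part of degree $j$ of the source of $\rho_m$, the group $\Delta_{e'}$ acts by $\theta^{m-j}$. So the $\chi$-eigenspace involves only degrees $j\equiv m-e'$ modulo $(p-1)e'$. Such a degree either equals $m-e'$ or exceeds $(p-2)e'$. We treat these two parts separately.

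Let $(\eta,f)$ be homogeneous of degree $j=m-e'$. Put $h=(f-\iota\eta)/e'$. The pair $(dh,mh)$ lies in the kernel of $\rho_m$, and
\[
(\eta,f)-(dh,mh)=(\eta',\iota\eta'),\qquad\text{where }\eta'=\eta-dh .
\]
By \eqref{eq:lead}, the element $\rho_m(\eta,f)$ is represented by a class in the image of $\rho$.

Now let $(\eta,f)$ have order greater than $(p-2)e'$. Then $\rho_m(\eta,f)$ is represented by the $\chi$-component of a sum of symbols $\{1+\varpi^ma,y\}$ in which $a$ has order at least $(p-2)e'$ in the $t_i$. In $B_e\otimes\cO_{L_{e'}}$ these variables are divisible by $\varpi^3$. Since $3(p-2)\ge p$, the symbols vanish there. This base change has degree prime to $p$, so the class maps to zero in $\Theta_e$. This completes the proof of (2).
\end{proof}

\end{document}
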